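\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage,hyperref}

\newcommand\cC{\mathcal{C}}
\newcommand\cM{\mathcal{M}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\cY{\mathcal{Y}}
\newcommand\bX{\mathbf{X}}
\newcommand\one{\mathbf{1}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{Ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Fusion categories $\otimes$-generated by an object whose principal graphs are trees}
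\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study objects of unitary fusion categories, and finite depth subfactors, whose two principal graphs are trees. We place no upper bound on the dimension. When the dimension exceeds $2$, we show that deleting the first branch vertex from either graph leaves a disjoint union of $ADE$ Dynkin diagrams. We then show that, with finitely many exceptions, the supertransitivity is $1,2,3,4,5,7,9$ or $11$.

It follows that the depth and the supertransitivity are bounded by an absolute constant. This answers Jones' question on supertransitivity in the case of finite trees, a class which contains the Haagerup, Asaeda--Haagerup and extended Haagerup subfactors. The main tool is an exact identity for the Galois conjugates of the spectral measure of a tree, which comes from the Drinfeld centre.
\end{abstract}

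\maketitle

\section{Introduction}\label{sec:intro}

An object $X$ of a unitary fusion category has two principal graphs, which record how the alternating products $X\otimes X^*\otimes X\otimes\cdots$ and $X^*\otimes X\otimes X^*\otimes\cdots$ decompose. When $X$ has dimension less than $2$ these graphs are $ADE$ Dynkin diagrams. This fact underlies the classification of subfactors of index less than $4$, and Edie-Michell's classification of fusion categories $\cC$ which are $\otimes$-generated by such an object and satisfy $\ad(\cC)=\langle X\otimes X^*\rangle$ \cite{EM1} (see also \cite{EM2}).

Past dimension $2$, classification has advanced by enumerating graphs, and has reached index $5\frac14$ \cite{Haa,JMS,AMP}. This search produced the Haagerup, Asaeda--Haagerup and extended Haagerup subfactors \cite{AH,BMPS}. Their principal graphs are again trees, each beginning with an unbranched arm. The length of this arm is called the \emph{supertransitivity}, and for these three examples it is $3$, $5$ and $7$. Jones asked whether it can be arbitrarily large \cite[Question 3.2.3]{Jon}, see also \cite[Question 2]{AMP}. A bound would be a precise form of the expectation that the $A$ and $D$ series have no exotic continuation.

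The closest earlier results use the fact that dimensions are cyclotomic integers. In this way Asaeda and Yasuda excluded the later members of the Haagerup family of graphs \cite{AY}. Calegari, Morrison and Snyder showed that lengthening one arm of a fixed graph gives only finitely many principal graphs of norm greater than $2$ \cite{CMS}, and Calegari and Guo extended this to several arms \cite{CG}. In these theorems the bound depends on the graph that was fixed.

In this paper we treat all trees and all dimensions at once.

\begin{theorem}\label{thm:main}
Let $X$ be a simple object of a unitary fusion category, or the generating bimodule of an irreducible finite depth subfactor. Suppose that $X$ has dimension greater than $2$ and that both its principal graphs are trees. Let $n-1$ be its supertransitivity.
\begin{enumerate}
\item Deleting the first branch vertex from either principal graph leaves a disjoint union of $ADE$ Dynkin diagrams. Their Coxeter numbers divide $n$, except possibly for some paths $A_{\ell-1}$ with $\ell<n$ which are attached at an end. Two such exceptional paths in the same graph satisfy $\gcd(\ell,\ell')\mid n$.
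\item Apart from finitely many pairs of principal graphs, $n$ is one of the following.
\end{enumerate}
\begin{center}\upshape
\begin{tabular}{c|l|l}
\toprule
$n$ & Diagrams with Coxeter number dividing $n$ & A known example\\
\midrule
$2$ & $A_1$ & Tambara--Yamagami\\
$3$ & $A_2$ & $2221$\\
$4$ & $A_1,A_3$ & Haagerup\\
$5$ & $A_4$ & $4442$\\
$6$ & $A_1,A_2,A_5,D_4$ & Asaeda--Haagerup\\
$8$ & $A_1,A_3,A_7,D_5$ & extended Haagerup\\
$10$ & $A_1,A_4,A_9,D_6$ & \\
$12$ & $A_1,A_2,A_3,A_5,A_{11},D_4,D_7,E_6$ & \\
\bottomrule
\end{tabular}
\end{center}
\end{theorem}

The values in the table are the $n\geq2$ with $\varphi(n)\leq4$. The finite set of exceptions in (2) does not depend on any bound for the dimension. To illustrate (1), the branches beyond the first branch vertex of the two Asaeda--Haagerup graphs are $A_5\sqcup D_4$ and $A_5\sqcup A_1$. For extended Haagerup they are $A_3\sqcup A_3$ and $A_3\sqcup A_1$. Pictures of the small index examples can be found in \cite{JMS,AMP}.

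\begin{cor}\label{cor:main}
There is an absolute bound on the depth, and hence on the supertransitivity, of all $X$ as in Theorem~\ref{thm:main}. For each $d$, only finitely many pairs of trees occur with $2<\dim X\leq d$. If such an $X$ $\otimes$-generates $\cC$ and $\ad(\cC)=\langle X\otimes X^*\rangle$, then $\cC$ is a cyclic extension of a category from a finite list depending only on $d$.
\end{cor}

We point out what is not proved. Theorem~\ref{thm:main} confines the graphs to finitely many families, parameterised by the multiplicities of the rooted diagrams, but it does not decide which multiplicities are realised. We do not list the exceptions, and the last step of our proof uses the subspace theorem, which is ineffective. We also do not settle Jones' question for graphs with cycles.

The paper is organised as follows. Section~\ref{sec:prelim} fixes notation and states the results that we cite. In Section~\ref{sec:shape} we prove part (1) by comparing left and right multiplication beyond the first branch vertex. One step there extends Ocneanu's triple point obstruction \cite{Haa} to vertices of any valence. In Section~\ref{sec:galois} we compute the first moment of every Galois conjugate of the spectral measure. Section~\ref{sec:bound} uses this identity to bound $n$. Comparing the weights of conjugate eigenvalues is an idea in the tradition of Feit and Higman \cite{FH}. Section~\ref{sec:mainproof} assembles the proof.

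It would be interesting to assume only that one of the two graphs is a tree. The identity of Section~\ref{sec:galois} needs no more than this, but the arguments of Section~\ref{sec:shape} use both graphs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Principal graphs}
Both situations in Theorem~\ref{thm:main} give a unitary multifusion category $\cM=\bigoplus_{i,j\in\{0,1\}}\cM_{ij}$, with unit $\one_0\oplus\one_1$, and a simple object $X\in\cM_{01}$ such that $\bX:=X\oplus X^*$ $\otimes$-generates $\cM$. For an object of a fusion category, the $\cM_{ij}$ consist of the summands of the four kinds of alternating product. We often omit the symbol $\otimes$. We write $d_Y$ for the dimension of $Y$, and put
\[ \delta:=d_X=q+q^{-1}\quad(q>1),\qquad \xi:=\delta^2-2,\qquad Q:=X\otimes X^*. \]

Let $R$ and $L$ be right and left multiplication by $\bX$ on the complexified Grothendieck ring $\Gr(\cM)$. In the basis $\Irr(\cM)$ these are commuting symmetric matrices. The graph of $R$ has two components, the \emph{principal graphs} $\Gamma_0$ and $\Gamma_1$. Here $\Gamma_i$ has vertex set $\Irr(\cM_{i0})\sqcup\Irr(\cM_{i1})$, root $\one_i$, norm $\delta$, and Frobenius--Perron eigenvector $(d_Y)$. Duality carries the graph of $R$ to the graph of $L$. Every edge of $L$ joins a vertex of $\Gamma_0$ to a vertex of $\Gamma_1$. The \emph{depth} of a simple object $Y$ is the least $k$ with $Y\subseteq\bX^{k}$.

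\emph{For the rest of the paper $\delta>2$, and $\Gamma_0$ and $\Gamma_1$ are trees.} In particular they have no multiple edges. Each vertex $Y$ of positive depth then has exactly one $R$-neighbour $p_RY$ of smaller depth, and exactly one $L$-neighbour $p_LY$ of smaller depth. We call $Y$ a \emph{child} of $p_RY$.

By Frobenius reciprocity, $\Gamma_0$ and $\Gamma_1$ have the same number of closed walks of each length at the root. Neither is a path, as $\delta>2$. So they have their first vertices of valence at least $3$ at the same depth $n-1\geq1$. We call these vertices $W_0$ and $W_1$. The graph $\Gamma_i- W_i$ consists of the \emph{tail} $A_{n-1}$, which contains the root, and of at least two \emph{branches}. Each branch contains a single vertex of depth $n$, by which it is attached to $W_i$.

\subsection{The spectral measure}
Define monic polynomials $[k]\in\ZZ[t]$ and $T_k\in\ZZ[x]$ for $k\geq1$ by
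\[ [k](2\cos\theta)=\frac{\sin k\theta}{\sin\theta},\qquad T_k(z+z^{-1})=z^k+z^{-k}, \]
and put $T_0=2$. For $1\leq k\leq n$, the vertex of $\Gamma_i$ at depth $k-1$ is $[k](R)\one_i$, and it has dimension $[k](\delta)$.

Let $\mu$ be the spectral measure of $\Gamma_i$ at its root. It is a symmetric probability measure, independent of $i$. Let $\nu$ be its image under $t\mapsto x=t^2-2$. The moments of $\nu$ are integers. Hence its atoms form a Galois-stable set of algebraic integers, and $\nu(\sigma x)=\sigma(\nu(x))$ for all $\sigma\in\Gal(\overline\QQ/\QQ)$.

The polynomials $[1],\dots,[n]$ are orthonormal for $\mu$, so Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\mu(t)\leq\Big(\sum_{k=1}^n[k](t)^2\Big)^{-1}.
\end{equation}
The moments of $\mu$ up to order $2n-2$ are those of $A_\infty$, that is, of the semicircle law. Thus
\begin{equation}\label{eq:moments}
\int T_b\,d\nu=0\qquad\text{for }2\leq b\leq n-1.
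\end{equation}

For a component $\Delta$ of $\Gamma_i-W_i$, let $G_\Delta(t)$ be the diagonal entry of $(t-\Delta)^{-1}$ at the vertex attached to $W_i$. Its poles are simple, with positive residues summing to $1$. Summing over all components, including the tail, put
\[ \Phi(t):=t-\sum_\Delta G_\Delta(t). \]
The resolvent of the tail has entry $[n-1]/[n]$ at each end, and entry $1/[n]$ between its two ends. Taking the Schur complement at $W_i$ therefore gives
\begin{equation}\label{eq:green}
\int\frac{d\mu(s)}{t-s}=\frac{[n-1](t)}{[n](t)}+\frac1{[n](t)^2\,\Phi(t)}.
\end{equation}

\begin{lemma}\label{lem:atoms}
Every eigenvalue of $\Gamma_i$ is an atom of $\mu$. The atoms of $\mu$ which are not roots of $[n]$ are exactly the zeros of $\Phi$, and at these $\mu(t)^{-1}=[n](t)^2\Phi'(t)$.
\end{lemma}
\begin{proof}
The sum of the coefficients of $\one_0$ and $\one_1$ is a faithful positive functional on the finite dimensional $C^*$-algebra $\Gr(\cM)$. It is therefore positive on every spectral projection of $\bX$, and the resulting measure is $2\mu$. The second statement follows from \eqref{eq:green}, since the roots of $[n]$ are poles of $\Phi$.
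\end{proof}

\subsection{The Drinfeld centre}
An object of $\cZ(\cM)$ has the form $Z=Z_0\oplus Z_1$ with $Z_i\in\cM_{ii}$, and $Z\mapsto Z_i$ is a braided equivalence $\cZ(\cM)\to\cZ(\cM_{ii})$ \cite[Theorem 2.5.1]{KZ}. The forgetful functor has an adjoint $I$, and the underlying object of $I(A)$ is $\bigoplus_{Y\in\Irr(\cM)}Y\otimes A\otimes Y^*$ \cite[Proposition 5.4]{ENO}.

Let $\cC$ be a unitary fusion category of global dimension $D$, and let $\tau$ be the coefficient of the unit on $\Gr(\cC)$. Then $\tau=\sum_Ef_E^{-1}\tr_E$, where $E$ runs over the irreducible representations of $\Gr(\cC)$ and $f_E$ is the formal codegree. Let $s$ be the unnormalised $S$-matrix of $\cZ(\cC)$, which is symmetric and invertible.

\begin{theorem}[{\cite[Theorem 2.13]{Ost}}]\label{thm:ostrik}
For each $E$ there is a unique simple object $Z_E$ of $\cZ(\cC)$ such that every simple $Z\in\cZ(\cC)$ acts on $E$ by the scalar $s_{Z,Z_E}/d_{Z_E}$. The map $E\mapsto Z_E$ is injective, $d_{Z_E}=D/f_E$, and $\dim\Hom_\cC(\one,Z_E)=\dim E$.
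\end{theorem}

\subsection{Results from number theory}
Dimensions in fusion categories are cyclotomic integers \cite[Corollary 8.54]{ENO}. Hence $K:=\QQ(\xi)=\QQ(d_Q)$ is an abelian extension of $\QQ$. We write $h$ for its degree. We will use a special case of a theorem of Amoroso and Zannier, and Schmidt's subspace theorem.

\begin{theorem}[{\cite[Theorem 1.1]{AZ}}]\label{thm:AZ}
There is a constant $c>0$ such that every non-zero algebraic number which is not a root of unity, and has degree at most $2$ over an abelian extension of $\QQ$, has logarithmic Weil height at least $c$.
\end{theorem}

\begin{theorem}[{\cite[Chapter VI]{Sch}}]\label{thm:schmidt}
Let $\Lambda_0,\dots,\Lambda_g$ be linearly independent linear forms in $g+1$ variables with algebraic coefficients, and let $\epsilon>0$. The non-zero $\mathbf u\in\ZZ^{g+1}$ with $|\prod_i\Lambda_i(\mathbf u)|<\|\mathbf u\|^{-\epsilon}$ lie in finitely many proper subspaces of $\QQ^{g+1}$.
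\end{theorem}

The letter $C$ denotes an absolute positive constant, which may change from line to line.

\section{The shape of the principal graphs}\label{sec:shape}

Let $R^+$ and $L^+$ be the restrictions of the matrices $R$ and $L$ to the vertices of depth at least $n$. The components of the graph of $R^+$ are the branches.

\begin{lemma}\label{lem:commute}
The matrices $R^+$ and $L^+$ commute.
\end{lemma}
\begin{proof}
Let $A$ and $B$ have depth at least $n$. The difference $(RL)_{AB}-(R^+L^+)_{AB}$ is $1$ if $A$ and $B$ have depth $n$ and $p_RA=p_LB$, and is $0$ otherwise. A vertex $A$ of $\Gamma_i$ at depth $n$ has $p_RA=W_i$ and $p_LA=W_{1-i}$. So the difference is $1$ exactly when $A$ and $B$ have depth $n$ and lie in different principal graphs. The same holds with $R$ and $L$ exchanged, and $RL=LR$.
\end{proof}

We call a component of the graph of $R^++L^+$ a \emph{block}. Each block is a union of branches. There are two cases to consider.

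\begin{lemma}\label{lem:two}
Suppose that a block contains two branches of the same principal graph. Then every branch in the block is an $ADE$ diagram whose Coxeter number divides $n$.
\end{lemma}
\begin{proof}
The Frobenius--Perron eigenspace of $R^++L^+$ on the block is one dimensional. By Lemma~\ref{lem:commute} it is preserved by $R^+$. So $R^+$ has a strictly positive eigenvector on the block, and all the branches in the block have the same norm $\lambda$.

Take the Frobenius--Perron vectors of two branches in $\Gamma_i$, scaled to agree at the two vertices of depth $n$. Their difference is an eigenvector of $\Gamma_i$ with eigenvalue $\lambda$. Thus $\lambda$ is an atom of $\mu$. It is also a pole of $\Phi$, so Lemma~\ref{lem:atoms} gives $[n](\lambda)=0$. In particular $\lambda<2$, and the branches are $ADE$ diagrams with $\lambda=2\cos(\pi/\ell)$, where $\ell$ is the Coxeter number. This is a root of $[n]$ only if $\ell\mid n$.
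\end{proof}

\begin{lemma}\label{lem:one}
Suppose that a block contains at most one branch of each principal graph. Then every branch in the block is a path $A_{\ell-1}$ attached at an end, and $\ell\leq n$.
\end{lemma}
\begin{proof}
If $Y$ has depth greater than $n$, then $p_LY$ lies in the same block as $Y$ and in the other principal graph. So a block with a single branch is a single vertex. Suppose then that the block has two branches, attached by $A\in\Gamma_0$ and $B\in\Gamma_1$, and that one of them contains a vertex with at least two children. We will reach a contradiction.

First we claim that both branches contain such a vertex. Suppose that at each depth from $n$ to $j$ the block has just one vertex in each graph, and let $A_j$ and $B_j$ be those at depth $j$. Then $p_RA_j=p_LB_j$, and every child $Y$ of $A_j$ has $p_LY=B_j$. So $(RL)_{A_jB_j}$ is one more than the number of children of $A_j$. In the same way $(LR)_{A_jB_j}$ is one more than the number of children of $B_j$. These numbers are equal, and the claim follows by induction.

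Put $\rho(Y)=d_Y/d_{p_RY}$, and let $a=\rho(A)$ and $b=\rho(B)$. The eigenvector equation reads
\[ \rho(Y)=\Big(\delta-\sum_{p_RY'=Y}\rho(Y')\Big)^{-1}. \]
Hence $\rho(Y)\geq1/\delta$ always, and $\rho(Y)>1/q$ whenever the sum exceeds $1/q$. As $2/\delta>1/q$, this holds at a vertex with two children, and then at each of its ancestors in the branch. So $a,b>1/q$. Evaluating brackets at $\delta$, the values of $\rho$ on the children of $W_i$ sum to
\[ \frac{[n+1]}{[n]}=q+\frac{q^{-n}}{[n]}<q+\frac1\delta . \]
Since $W_i$ has at least two children, we obtain
\begin{equation}\label{eq:ab}
1/q<a<q,\qquad 1/q<b<q.
\end{equation}

Let $p\in\End(W_0\bX)$ be the projection onto $A$. Let $p'\in\End(\bX W_0)$ be the projection onto the complement $U$ of $B$. Consider the projections $P=1\otimes p$ and $P'=p'\otimes1$ of $\bX W_0\bX$. The right partial trace of $p$ is the scalar $d_A/d_{W_0}$, because $W_0$ is simple. Therefore
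\[ \frac{d_A}{d_{W_0}}(\delta d_{W_0}-d_B)=\Tr(PP')=\sum_{Y\in\Irr(\cM)}d_Y\tr\big(PP'\,\big|\,\Hom(Y,\bX W_0\bX)\big). \]
Only common summands $Y$ of $\bX A$ and $U\bX$ contribute. The summands of $\bX A$ are $W_1$, with multiplicity one, and vertices of depth $n+1$ in our block. Each of the latter has $p_RY=B$, so it is not a summand of $U\bX$. Only $Y=W_1$ remains, and there $P$ has rank one. So the right hand side is at most $d_{W_1}=d_{W_0}$. This gives $a(\delta-b)\leq1$, and symmetrically $b(\delta-a)\leq1$.

With $c=\min(a,b)$ we get $c(\delta-c)\leq1$, that is, $(c-q)(c-1/q)\geq0$. This contradicts \eqref{eq:ab}. So each branch is a path $A_{\ell-1}$ attached at an end. Its far end has dimension $[n](\delta)/[\ell](\delta)\geq1$, so $\ell\leq n$.
\end{proof}

\begin{dfn}
An \emph{exceptional leg} is a branch whose Coxeter number $\ell$ does not divide $n$.
\end{dfn}

\begin{prop}\label{prop:shape}
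Part (1) of Theorem~\ref{thm:main} holds, and every vertex has depth at most $2n-2$. Every atom of $\nu$ other than $\xi$ lies in $[-2,2)$. Every atom which is not conjugate to $\xi$ has the form $\zeta+\zeta^{-1}$ for a root of unity $\zeta$.
\end{prop}
\begin{proof}
By Lemmas~\ref{lem:two} and~\ref{lem:one}, only the condition on two exceptional legs in one graph is missing from part (1). If $k=\gcd(\ell,\ell')>1$, then both legs have an eigenvector with eigenvalue $2\cos(\pi/k)$ which is non-zero at the attached end. As in Lemma~\ref{lem:two}, this number is both an atom of $\mu$ and a pole of $\Phi$, so $k\mid n$. Each branch has at most $n-1$ vertices, which bounds the depth.

The graph $\Gamma_0-W_0$ has norm less than $2$. By interlacing, $\pm\delta$ are the only eigenvalues of $\Gamma_0$ outside $(-2,2)$. The last statement follows from Kronecker's theorem.
\end{proof}

\section{Galois conjugates of the spectral measure}\label{sec:galois}

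A tree has one more vertex than it has edges. We now interpret this count in the centre. For $Z\in\cZ(\cM)$ put
\[ v_i(Z):=\dim\Hom(\one_i,Z_i),\qquad w(Z):=\dim\Hom(Q,Z_0)=\dim\Hom(X,Z_0X). \]

\begin{lemma}\label{lem:euler}
If $Z\not\cong\one$ is simple and $v_0(Z)>0$, then $w(Z)=v_0(Z)+v_1(Z)$.
\end{lemma}
\begin{proof}
Let $Z\not\cong\one$ be simple, with half-braiding $c_X:Z_0X\to XZ_1$. Consider the map
\[ \Hom(\one_0,Z_0)\oplus\Hom(\one_1,Z_1)\to\Hom(X,Z_0X),\qquad (u_0,u_1)\mapsto u_0\otimes1_X-c_X^{-1}(1_X\otimes u_1). \]
An element of the kernel is a morphism $\one\to Z$ in $\cM$ which is compatible with the half-braiding at $X$. The objects at which it is compatible are closed under duals, tensor products and summands. So it is a morphism in $\cZ(\cM)$, and hence is zero. This shows that $w(Z)\geq v_0(Z)+v_1(Z)$.

Now take $I(\one_0)\cong\bigoplus_Zv_0(Z)\,Z$. Its underlying object is the sum of the $YY^*$ over $Y\in\Irr(\cM_{00})\sqcup\Irr(\cM_{10})$. So $(v_0+v_1)(I(\one_0))$ is the number of vertices of $\Gamma_0$, while
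\[ w(I(\one_0))=\sum_{Y\in\Irr(\cM_{00})}\dim\End(Y^*X) \]
is the number of edges. Therefore
\[ \sum_Zv_0(Z)\big(w(Z)-v_0(Z)-v_1(Z)\big)=-1. \]
The unit object contributes $-1$. All the other terms are non-negative, so they vanish.
\end{proof}

\begin{prop}\label{prop:galois}
Let $\sigma\in\Gal(\overline\QQ/\QQ)$. Then $\int f(\sigma x)\,d\nu(x)$ is an integer for every $f\in\ZZ[x]$, and
\[ \int\sigma x\,d\nu(x)=\begin{cases}-1&\text{if }\sigma\xi=\xi,\\ \phantom{-}0&\text{if }\sigma\xi\neq\xi.\end{cases} \]
\end{prop}
\begin{proof}
Put $\gamma=\sigma^{-1}$, and apply Theorem~\ref{thm:ostrik} to $\cM_{00}$. The character $Y\mapsto\gamma(d_Y)$ has formal codegree $\gamma(D)$. Let $V$ be the corresponding simple object of the centre. Then $d_V=D/\gamma(D)$, and $V$ is characterised by
\begin{equation}\label{eq:V}
s_{Z,V}=d_V\,\gamma(d_Z)\qquad\text{for all simple }Z\in\cZ(\cM).
\end{equation}
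By the symmetry of $s$, the object $V_0$ acts on an irreducible representation $E$ by
\[ \frac{d_V\,\gamma(d_{Z_E})}{d_{Z_E}}=\frac{f_E}{\gamma(f_E)}. \]
If $m_E(x)$ is the multiplicity of $x$ as an eigenvalue of $Q-2$ on $E$, then $\nu(x)=\sum_Em_E(x)/f_E$. Hence
\[ \tau\big(V_0\,f(Q-2)\big)=\sum_E\frac{\tr_Ef(Q-2)}{\gamma(f_E)}=\sum_x\gamma(\nu(x))f(x)=\int f(\sigma x)\,d\nu(x). \]
The left hand side is an integer. For $f(x)=x$ it equals $w(V)-2v_0(V)$, and $v_0(V)=1$.

The dimensions in $\cM_{00}$ span the eigenspace of the integer matrix $Q$ for the simple eigenvalue $\delta^2$, so they lie in $K$. If $\sigma\xi=\xi$, it follows that $V=\one$ and $w(V)=1$. If $\sigma\xi\neq\xi$, then $V\not\cong\one$. Condition \eqref{eq:V} refers only to the centre, so $V$ also corresponds to the character $Y\mapsto\gamma(d_Y)$ of $\Gr(\cM_{11})$. Thus $v_1(V)=1$, and Lemma~\ref{lem:euler} gives $w(V)=2$.
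\end{proof}

\section{Bounding the supertransitivity}\label{sec:bound}

We first bound $n$ by a power of $\log\xi$. This leaves the case where $\xi$ is larger than any fixed power of $n$, and there the zeros of $\Phi$ can be located precisely.

\subsection*{A bound in terms of the dimension}

\begin{prop}\label{prop:small}
We have $n\leq C(\log\xi)^{12}$. In particular, only finitely many pairs of principal graphs occur with $\delta$ below a given bound.
\end{prop}
\begin{proof}
The algebraic integer $q^2$ is a root of $z^2-\xi z+1$. By Proposition~\ref{prop:shape}, none of its other conjugates lies outside the unit circle. Its degree is at least $h$, so its height is at most $(\log\xi)/h$. Theorem~\ref{thm:AZ} gives $h\leq C\log\xi$.

For $|t|\leq2$, the identity $[k]^2+[k+1]^2-t[k][k+1]=1$ gives $[k]^2+[k+1]^2\geq\frac12$. So \eqref{eq:bessel} gives $\nu(x)\leq8/n$ for $x\neq\xi$. As $[k](\delta)\geq\delta$ for $k\geq2$, it also gives $\xi\nu(\xi)\leq4/n$.

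Let $\bar x$ be the average of the conjugates of $x$ over $K$. Averaging Proposition~\ref{prop:galois} over $\Gal(\overline\QQ/K)$ shows that $\int\bar x\,d\nu=-1$. The conjugates of $\xi$ lie in $K$, and contribute at most $20h/n$ in absolute value. Any other atom is $x=\zeta+\zeta^{-1}$, with $\zeta$ of some order $M$. At most $n^{1/2}$ atoms have $M\leq n^{1/4}$, and they contribute at most $16n^{-1/2}$.

The group $\Gal(\overline\QQ/K)$ acts on $\zeta$ through a subgroup of $(\ZZ/M)^\times$ of index at most $h$. So the average of the conjugates of $\zeta$ over $K$ is $\varphi(M)^{-1}$ times a sum of at most $h$ Gauss sums, each of modulus at most $\sqrt M$. Thus $|\bar x|\leq ChM^{-1/3}$, and the atoms with $M>n^{1/4}$ contribute at most $Chn^{-1/12}$. Altogether $1\leq Chn^{-1/12}$, which gives the bound.

Finally, the graphs have depth at most $2n-2$ and valence at most $\delta^2$.
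\end{proof}

\subsection*{The spectrum when the dimension is large}

For the rest of this section we suppose that there is a sequence of examples with
\begin{equation}\label{eq:sequence}
\xi\to\infty\qquad\text{and}\qquad g:=\varphi(n)/2\geq3.
\end{equation}
All statements are made for sufficiently late terms of the sequence. We write $u\lessapprox v$ if $u\leq n^Cv$. By Proposition~\ref{prop:small}, $n^C=o(\xi^\epsilon)$ for every $\epsilon>0$.

We work with $\Gamma_0$. Let $m$ be the valence of $W_0$, and write
\[ \Phi(t)=t-\sum_y\frac{r(y)}{t-y},\qquad r(y)>0,\qquad\sum_yr(y)=m. \]
As $\Phi(\delta)=0$ and $1/\delta\leq G_\Delta(\delta)\leq1/(\delta-2)$, we have $m=(1+o(1))\xi$.

By Proposition~\ref{prop:shape}, the poles of $\Phi$ are the roots of $[n]$ together with the roots of
\[ \Psi:=\prod_\ell\Psi_\ell,\qquad\Psi_\ell:=\frac{[\ell]}{[\gcd(\ell,n)]}, \]
where $\ell$ runs over the exceptional legs. The polynomial $[n]\Psi$ has no repeated roots. We call the roots of $\Psi$ the \emph{weak poles}. Let $\cY$ be the set of weak poles, and let $N=|\cY|\leq n^2$. A weak pole $y=2\cos\theta$ comes from a single leg $\ell(y)$, so
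\begin{equation}\label{eq:residue}
r(y)=\frac{2\sin^2\theta}{\ell(y)}.
\end{equation}
The tail contributes $2\sin^2\theta/n$ at each root of $[n]$. So $r(y)\gtrapprox1$ at every pole.

The function $\Phi$ increases between its poles. So $\Phi=P/([n]\Psi)$, where $P\in\ZZ[t]$ is monic of degree $n+N$ and has simple roots. These are $\pm\delta$, and one \emph{inner root} between each two consecutive poles. We call an inner root $t$ \emph{conjugate} if $t^2-2$ is conjugate to $\xi$. There are $2(h-1)$ of these. We call the other inner roots \emph{cyclotomic}. By Proposition~\ref{prop:shape} they have the form $2\cos(\pi j/M)$, and $M\lessapprox1$ because their degree is at most $\deg P$. The poles and the numbers $\pm2$ also have this form. Hence:
\begin{equation}\label{eq:sep}
\text{the poles, the cyclotomic roots and $\pm2$ are at mutual distance $\gtrapprox1$.}
\end{equation}
For the same reason $|[n](t)|\gtrapprox1$ at each weak pole and each cyclotomic root. We also note that $|[n]|\leq n$ and $|[n]'|\leq n^3$ on $[-2,2]$. By Lemma~\ref{lem:atoms}, an inner root has
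\begin{equation}\label{eq:weight}
\frac1{\mu(t)}=[n](t)^2\Big(1+\sum_y\frac{r(y)}{(t-y)^2}\Big).
\end{equation}

\begin{lemma}\label{lem:crude}
Every inner root satisfies $\xi^{-2}\lessapprox\mu(t)\lessapprox\xi^{-1}$.
\end{lemma}
\begin{proof}
The sum in \eqref{eq:weight} is at least $m/16$, which gives the upper bound for cyclotomic roots. For a conjugate root, choose $\sigma$ with $\sigma(t^2-2)=\xi$. Then $\sigma\xi\neq\xi$, so $\int(\sigma x+2)\,d\nu=2$ by Proposition~\ref{prop:galois}. The integrand is non-negative, so $\delta^2\mu(t)\leq2$.

For the lower bound, let $y$ be a pole nearest to $t$. By \eqref{eq:sep} the other poles are at distance $\gtrapprox1$ from $t$. So they contribute $\lessapprox\xi$ to \eqref{eq:weight}, and the equation $\Phi(t)=0$ gives $r(y)/|t-y|\lessapprox\xi$. As $r(y)\gtrapprox1$, we get $r(y)/(t-y)^2\lessapprox\xi^2$.
\end{proof}

Let $F=\QQ(\cos(2\pi/n))$, a field of degree $g$. We call a conjugate root $t$ \emph{light} if $t^2-2=\sigma^{-1}\xi$ for some $\sigma$ which is non-trivial on $F$.

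\begin{lemma}\label{lem:light}
We have $F\subseteq K$. Every light root satisfies $\mu(t)\lessapprox\xi^{-2}$, and every conjugate root satisfies $\mu(t)\geq1/(4\xi^2)$.
\end{lemma}
\begin{proof}
Suppose that $\sigma$ sends $e^{2\pi i/n}$ to $e^{\pm2\pi ia/n}$, where $1\leq a\leq n/2$. Let $k\in\{1,2\}$, and choose $0\leq b\leq n/2$ with $b\equiv\pm ka\pmod n$. A root of $[n]$ gives $x=2\cos(2\pi j/n)$, and at such a point $T_k(\sigma x)=T_b(x)$. The atoms coming from inner roots have total mass $\lessapprox\xi^{-1}$ by Lemma~\ref{lem:crude}. Moreover \eqref{eq:bessel} gives $\nu(\xi)\leq2q^{2-2n}$, so $\nu(\xi)T_b(\xi)\leq4q^{2-n}\leq C/\xi$. Since $|T_j|\leq2$ on $[-2,2]$, we conclude that
\begin{equation}\label{eq:compare}
\nu(\sigma^{-1}\xi)\,T_k(\xi)=\int T_k(\sigma x)\,d\nu-\int T_b\,d\nu+O(n^C/\xi).
\end{equation}

Suppose that $\sigma$ is non-trivial on $F$, so that $a\geq2$, and take $k=1$ and $b=a$. The second integral vanishes by \eqref{eq:moments}. The left hand side is positive, so the first integral cannot be $-1$. By Proposition~\ref{prop:galois} it is $0$, and $\sigma\xi\neq\xi$. This proves the first two statements.

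Now take $k=2$, with $\sigma^{-1}\xi=t^2-2$ for a conjugate root $t$. Both integrals are integers, so $2\mu(t)(\xi^2-2)$ is within $O(n^C/\xi)$ of an integer. It is $\gtrapprox1$ by Lemma~\ref{lem:crude}, so that integer is positive. Hence $2\mu(t)\xi^2\geq\frac12$.
\end{proof}

Put $h_0=[K:F]$. There are $2h_0(g-1)$ light roots, and $2(h_0-1)$ conjugate roots which are not light. Put $\eta=\xi^{-1/3}$. By \eqref{eq:sep}, the intervals $J_y=[y-\eta,y+\eta]$ for $y\in\cY$ are disjoint subsets of $(-2,2)$, and they contain no other pole and no cyclotomic root.

\begin{lemma}\label{lem:pair}
Every light root is at distance $\lessapprox\xi^{-1}$ from a weak pole. One can choose a conjugate root $y^*\in J_y$ for each $y\in\cY$ in such a way that every light root is chosen.
\end{lemma}
\begin{proof}
By the mean value theorem, the roots of $[n]$ contribute at most $n^6m$ to \eqref{eq:weight}. For a light root the total is $\gtrapprox\xi^2$, so some weak pole has $r(y)/(t-y)^2\gtrapprox\xi^2$. As $r(y)\leq1$, the first statement follows.

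Fix $y\in\cY$, and write $\Phi(t)=\Phi_y(t)-r(y)/(t-y)$. On $J_y$ we have $(m-1)/16\leq\Phi_y'\lessapprox\xi$. If $\Phi_y(y)\geq0$, then
\[ \Phi(y+\eta)\geq(m-1)\eta/16-1/\eta>0. \]
As $\Phi\to-\infty$ just to the right of $y$, there is a root in $(y,y+\eta)$. If $\Phi_y(y)<0$, there is similarly a root in $(y-\eta,y)$.

There is at most one root of $P$ in $J_y$ on each side of $y$. If there are two, $t_-<y<t_+$, then
\[ \frac{r(y)}{t_+-y}+\frac{r(y)}{y-t_-}=\Phi_y(t_+)-\Phi_y(t_-)\lessapprox\xi^{2/3}. \]
So both are at distance $\gtrapprox\xi^{-2/3}$ from $y$, and neither is light. Thus any choice of the roots $y^*$ has the required property.
\end{proof}

We can now factor
\[ P(t)=(t^2-\delta^2)\,P_1(t)\,P_2(t)\prod_{y\in\cY}(t-y^*). \]
Here $P_1\in\ZZ[t]$ is the monic polynomial whose roots are the cyclotomic roots, and $P_2$ is the monic real polynomial whose roots are the remaining conjugate roots. We have $\deg P_1P_2=n-2$. Let $e=\deg P_2$. No root of $P_2$ is light, so $e\leq2h_0-2$. Counting light roots then gives
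\begin{equation}\label{eq:count}
N\geq2h_0(g-1)\geq(e+2)(g-1).
\end{equation}

\begin{lemma}\label{lem:smallvalues}
Every weak pole satisfies $|P_1(y)P_2(y)|^2\leq10/\ell(y)$.
\end{lemma}
\begin{proof}
Taking the residue of $\Phi$ at $y$ gives $|P(y)|=r(y)\,|[n](y)\Psi'(y)|$. By \eqref{eq:sep} and the bound $N\leq n^2$,
\[ \prod_{y'\in\cY,\ y'\neq y}|y-y'^*|=(1+o(1))|\Psi'(y)|. \]
Likewise $[n](y^*)=(1+o(1))[n](y)$. The error terms are uniform in $y$. Therefore, using \eqref{eq:weight} and Lemma~\ref{lem:light},
\[ |P_1(y)P_2(y)|^2=(1+o(1))\frac{r(y)}{\xi^2}\cdot\frac{r(y)[n](y^*)^2}{(y-y^*)^2}\leq(1+o(1))\frac{r(y)}{\xi^2\mu(y^*)}\leq5r(y). \]
Now apply \eqref{eq:residue}.
\end{proof}

\subsection*{Excluding large supertransitivity}

The polynomial $P_1P_2$ is small at every weak pole. By \eqref{eq:count} there are many weak poles for each root of its non-integral factor $P_2$. For large $n$ this is incompatible with the integrality of a resultant.

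\begin{prop}\label{prop:bounded}
Along a sequence as in \eqref{eq:sequence}, the integer $n$ is bounded.
\end{prop}
\begin{proof}
For each root $z$ of $P_2$, choose a weak pole $y_z$ nearest to $z$. Let $\cY'$ be the set of weak poles which are not chosen, and let $N'=|\cY'|$. By \eqref{eq:count}, $N'\geq(e+2)(g-2)$. Distinct exceptional legs have distinct $\ell$, so at most $N'/2$ weak poles have $\ell(y)\leq\sqrt{N'}$. Lemma~\ref{lem:smallvalues} therefore gives
\begin{equation}\label{eq:upper}
\prod_{y\in\cY'}|P_1(y)P_2(y)|^2\leq10^{N'}(N')^{-N'/4}.
\end{equation}

We now bound this product from below. The number $\prod_{y\in\cY}P_1(y)$ is a non-zero integer, and each factor has absolute value at most $4^n$. So
\[ \prod_{y\in\cY'}|P_1(y)|\geq4^{-ne}. \]

For $P_2$ we need two facts. First, there are at most $Cn/\log n$ exceptional legs. Indeed, for each leg some prime $p\leq n$ divides $\ell$ to a higher power than it divides $n$, and by Proposition~\ref{prop:shape} no prime serves for two legs.

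Second, for $z\in[-2,2]$, the value $|\Psi_\ell(z)|$ is at least a quarter of the distance from $z$ to the roots of $\Psi_\ell$. To see this put $k=\gcd(\ell,n)$ and $z=2\cos\theta$, so that $\Psi_\ell(z)=\sin\ell\theta/\sin k\theta$. Let $\theta_0$ be a multiple of $\pi/\ell$ nearest to $\theta$. Then $|\sin\ell\theta|\geq\frac{2\ell}\pi|\theta-\theta_0|$. If $\theta_0$ is a multiple of $\pi/k$, then $|\Psi_\ell(z)|\geq2\ell/(\pi k)\geq1$. Otherwise $2\cos\theta_0$ is a root of $\Psi_\ell$, and $|\Psi_\ell(z)|\geq\frac\ell\pi|z-2\cos\theta_0|$.

Let $z$ be a root of $P_2$. By \eqref{eq:sep}, every weak pole other than $y_z$ is at distance $\gtrapprox1$ from $z$. Applying the second fact to each leg gives
\[ \prod_{y\in\cY,\ y\neq y_z}|z-y|\geq(n^{-C})^{Cn/\log n}\geq\exp(-Cn). \]
Passing to $\cY'$ removes at most $e\leq n$ further factors, each at most $4$. Multiplying over $z$, we get $\prod_{y\in\cY'}|P_2(y)|\geq\exp(-Cne)$.

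Comparing with \eqref{eq:upper} gives $N'(\frac14\log N'-\log10)\leq Cne$. As $N'\geq(e+2)(g-2)$, it follows that
\[ (g-2)\Big(\tfrac14\log(g-2)-\log10\Big)\leq Cn. \]
Since $\varphi(n)\log\log n/n$ is bounded below for large $n$, this bounds $n$.
\end{proof}

\subsection*{Excluding a fixed supertransitivity}

\begin{prop}\label{prop:none}
There is no sequence as in \eqref{eq:sequence}.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:bounded} we may assume that $n$, the set $\cY$, and $h_0$ are constant. Let $u=\Tr_{K/F}(\xi)$, an algebraic integer of $F$. Let $\sigma_1=\mathrm{id},\sigma_2,\dots,\sigma_g$ be the embeddings of $F$. Then $u=\xi+O(1)$. For $i\geq2$, the number $\sigma_iu$ is a sum of $h_0$ terms $t^2-2$ with $t$ light. By Lemma~\ref{lem:pair}, after passing to a subsequence there are fixed algebraic numbers $c_i$ with
\[ \sigma_iu=c_i+O(1/\xi)\qquad(2\leq i\leq g). \]

Write $u=\sum_ju_j\omega_j$ in an integral basis of $F$, and let $\mathbf u=(1,u_1,\dots,u_g)$. Then $\|\mathbf u\|=O(\xi)$. The linear forms
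\[ \Lambda_0=x_0,\qquad\Lambda_1=\sum_j\omega_jx_j,\qquad\Lambda_i=\sum_j\sigma_i(\omega_j)x_j-c_ix_0\quad(2\leq i\leq g) \]
are linearly independent, and $\prod_i\Lambda_i(\mathbf u)=O(\xi^{2-g})$. As $g\geq3$, Theorem~\ref{thm:schmidt} applies with $\epsilon=\frac12$. So infinitely many of the vectors $\mathbf u$ lie in one rational hyperplane. This means that there is a non-zero $\beta\in F$ such that $\Tr_{F/\QQ}(\beta u)$ is constant along a subsequence. But $\Tr_{F/\QQ}(\beta u)=\beta\xi+O(1)$, which is unbounded.
\end{proof}

\section{A proof of the main classification result}\label{sec:mainproof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Proposition~\ref{prop:shape}. Suppose that infinitely many pairs of principal graphs have $n$ outside the table, that is, $\varphi(n)\geq6$. By Proposition~\ref{prop:small} their norms are unbounded. They therefore contain a sequence as in \eqref{eq:sequence}, contradicting Proposition~\ref{prop:none}.
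\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main}, $n$ takes only finitely many values, and the depth is at most $2n-2$ by Proposition~\ref{prop:shape}. Finiteness for $\dim X\leq d$ is part of Proposition~\ref{prop:small}. The graph $\Gamma_0$ determines the global dimension of $\langle X\otimes X^*\rangle$. So this category has finitely many possible fusion rules, and by Ocneanu rigidity \cite[Theorem 2.31]{ENO} it lies in a finite list. Finally, if $X$ $\otimes$-generates $\cC$, then the degree of $X$ generates the universal grading group, so $\cC$ is a cyclic extension of $\ad(\cC)$.
\end{proof}

\end{document}
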